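# On the Number of Space Groups in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of $n$-dimensional crystallographic space groups is shown to be asymptotic to $7.3719\ldots\times 2^{n^2-n}/n!$. Almost every one of them fibers in exactly $n$ directions and can be named by a binary code of length $2n$. The proof builds an arbitrary group by successive fibrations, and bounds the number of couplings available at each step.

## 1 Introduction

Let $s_n$ be the number of $n$-dimensional space groups up to isomorphism. Bieberbach proved that it is finite. For $n=2,\dots,6$ it is $17$, $219$, $4783$, $222018$ and about $2.89\times10^7$ [PS]. Appendix I gives the definitions and the results we quote.

Schwarzenberger [Sch] constructed $2^{n^2-o(n^2)}$ groups and conjectured that this is the true rate of growth. The best published upper bound that we know is Buser's $\exp\exp(4n^2)$ [Bus], and Burde's survey [Bur] records the conjecture as open.

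Conway, Delgado Friedrichs, Huson and Thurston [CDHT] found 184 of the 219 three-dimensional groups by fibering them over plane groups. We show that in high dimensions fibration accounts for almost all the groups, and we count them.

**Theorem.** *Put $\theta=\prod_{i\ge1}(1-2^{-i})^{-1}\sum_{k\in\mathbb Z}2^{-k^2}=7.3719\ldots$. Then*
$$s_n=\bigl(\theta+O(2^{-n/9})\bigr)\,\frac{2^{\,n^2-n}}{n!}.$$
*All but a proportion $O(2^{-n/9})$ of the space groups are the groups $\Gamma_U$ of good codes, defined in Section 2.1. These preserve exactly $n$ directions, and their point groups consist of sign changes in those directions.*

In particular Schwarzenberger's conjecture holds. For $n=4,5,6$ the ratio of $s_n$ to the main term is about $3.8$, $3.4$, $2.6$.

The closest earlier result we know is the count of subgroups of the symmetric group, up to a factor $2^{o(n^2)}$, by Roney-Dougal and Tracey [RT]. Like them, we reduce to small blocks and count subdirect products by Goursat's lemma. The passage from a rough count to an exact one is in the spirit of Kleitman and Rothschild [KR], and Section 4.1 is in that of Kleitman and Winston [KW]. Through the results quoted, the proof depends on the classification of finite simple groups.

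We begin with the typical groups. Seven auxiliary Facts are stated where they are needed and proved in Appendices II and III. Logarithms are to base 2, $n$ is large, and all estimates are uniform.

## 2 The Typical Groups

### 2.1 Groups from Codes

Let $D$ be the group generated by the reflections $x\mapsto-x$ and $x\mapsto1-x$. Its derived group $D'$ consists of the even translations, and $D/D'=\mathbb F_2^2$ has the two classes of reflections as a basis. So every *code*, that is, every subspace $U\le\mathbb F_2^{2n}$, has a preimage $\Gamma_U$ in $D^n$, which is a space group. For example, $U=\mathbb F_2^6$ gives $Pmmm$.

The affine normalizer of $D^n$ acts on $\mathbb F_2^{2n}$ as the group $\Omega_n$, of order $2^nn!$, that permutes the $n$ pairs of basis vectors and interchanges the vectors within pairs.

Write $\omega_j$ for the nonzero alternating form on the $j$th copy of $\mathbb F_2^2$. For a nonempty set $T$ of indices put $\omega_T=\sum_{j\in T}\omega_j$. We call $U$ *good* if it projects onto each $\mathbb F_2^2$, the $n$ sign characters of $D^n$ are distinct on $\Gamma_U$, and no $\omega_T$ vanishes on $U$.

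For good $U$ the axes are the only invariant directions. An affine map conjugating one such group to another therefore normalizes $D^n$. Hence *two good codes give isomorphic groups just when they are equivalent under $\Omega_n$.*

We shall need the following remark about commutators.

**(2.1)** *Let $\Sigma\le D^b$ project onto every factor, and suppose that no $\omega_T$ vanishes on its image in $\mathbb F_2^{2b}$. If $\Sigma$ is normalized by a subgroup of $D^b$ on which the $b$ sign characters are distinct, then $\Sigma'=(D')^b$.*

For identify $(D')^b$ with $\mathbb Z^b$. Modulo 2 the $j$th coordinate of $[g,h]$ is $\omega_j(g,h)$, so $\Sigma'$ has odd index. At an odd prime, the distinct characters split $\Sigma'\otimes\mathbb Z_p$ into the sum of its projections, and each of these is all of $\mathbb Z_p$.

### 2.2 Counting the Codes

Let $g_N$ be the number of subspaces of $\mathbb F_2^N$. The formula for Gaussian binomial coefficients shows that $g_N$ lies between constant multiples of $2^{N^2/4}$, and that $g_{2n}=(\theta+O(2^{-n}))2^{n^2}$.

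If $\omega_T$ vanishes on $U\le\mathbb F_2^{2b}$ and $|T|=t$, then the projection of $U$ to $T$ lies in one of $\prod_{i\le t}(2^i+1)$ Lagrangian subspaces. So the number of such $U$ is at most
$$g_{2b-t}\prod_{i\le t}(2^i+1)=O\bigl(2^{\,b^2-bt/4+t/2}\bigr).\tag{2.2}$$
A code that fails either of the other two conditions lies in one of $O(n^2)$ hyperplanes. Summing, we find that all but a proportion $O(n2^{-n/4})$ of the codes are good.

Next let $\sigma$ permute the basis of $\mathbb F_2^N$, and let $\rho$ be the rank of $\sigma-1$. The number of $\sigma$-invariant subspaces is at most
$$\min\bigl(g_\rho\, g_{N-\rho},\ 2^{N(N-\rho)}\bigr).\tag{2.3}$$
For the first bound, choose $U_0=(\sigma-1)U$, and then choose $U$ between $U_0$ and $(\sigma-1)^{-1}U_0$. For the second, $\sigma$ has $N-\rho$ cycles, so every $\mathbb F_2[\sigma]$-submodule is generated by $N-\rho$ vectors.

At most $\min(N^{2\rho},N!)$ permutations have a given $\rho$. We use the first bound in (2.3) when $\rho\le N-\sqrt N$ and the second otherwise. Burnside's lemma then gives the following, as in the enumeration of binary codes by Wild [Wil] and Hou [Hou].

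**(2.4)** *If $\Omega_b$ acts on the first $2b$ basis vectors of $\mathbb F_2^N$, it has $(1+O(N^22^{-N/4}))\,g_N/|\Omega_b|$ orbits on subspaces.*

Summary: the good codes give $(\theta+O(n2^{-n/4}))2^{n^2-n}/n!$ space groups, and the other codes give no more than the error term.

### 2.3 Clean Lines

The *components* of a space group $\Gamma$ are the isotypic components of the rational representation of its point group, and a *line* is a component of dimension 1. A line is *clean* if $\Gamma$ induces $D$ on it and the corresponding translation group $D'$ lies in $\Gamma'$. We call a space group *isotypic* if it has only one component.

**Fact 1.** *If $\Delta$ is isotypic of dimension $m\ge2$ and $K\trianglelefteq\Delta$, then $K^{ab}$ is generated as a $\Delta$-module by at most $15m/8$ elements.*

For a set $S$ of components, let $\Gamma_S$ be the group induced on their sum and $\Gamma^S$ the kernel of $\Gamma\to\Gamma_S$. Define the *deficit*
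$$\delta(S)=2\dim S-\dim\operatorname{Hom}(\Gamma_S,\mathbb F_2).$$

Adjoin to $S$ a component on which $\Gamma$ induces $\Delta$ and $\Gamma^S$ induces $K$. The last term grows by at most the dimension of the space of $\Delta$-invariant homomorphisms $K\to\mathbb F_2$. So a component of dimension $m\ge2$ raises $\delta$ by at least $m/8$. A line never lowers $\delta$, and raises it by at least 1 unless $K=\Delta\cong D$.

We now build a *chain* of sets $S$. It starts with all the components that are not lines, and continues by two rules.

1. If $\Gamma^S$ does not induce the full group $\Delta\cong D$ on some line outside $S$, adjoin that line.
2. Otherwise, if some $\omega_T$ with $T$ outside $S$ vanishes on the image of $\Gamma^S$, adjoin $T$.

Under the second rule the image of $\Gamma^S$ in $\mathbb F_2^{2|T|}$ has dimension at most $|T|$. When the lines of $T$ are adjoined one at a time, at most half of them can therefore have $K=\Delta\cong D$, so $\delta$ rises by at least $|T|/2$. When neither rule applies, (2.1) applies to $\Gamma^S$. We have proved:

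**(2.5)** *Every set $S$ in the chain has $\delta(S)\ge\frac18\dim S$, and all the lines outside the last set are clean.*

### 2.4 Groups with Many Clean Lines

Suppose $\Gamma$ has exactly $b=n-k$ clean lines, and let $\Gamma_0$ be the group induced on the other $k$ dimensions. Then $\Gamma'=\Gamma_0'\times(D')^b$, so $\Gamma_0$ has no clean line. By (2.5), $\dim\operatorname{Hom}(\Gamma_0,\mathbb F_2)\le15k/8$.

Now $\Gamma$ is the preimage of a subgroup of $\Gamma_0\times\mathbb F_2^{2b}$ that projects onto $\Gamma_0$, and so contains all squares in $\Gamma_0$. Thus $\Gamma$ is determined by $\Gamma_0$ and an $\Omega_b$-orbit of subspaces of $\mathbb F_2^N$, where $N\le2n-k/8$.

If $k=0$ then $\Gamma$ comes from a code. If $1\le k\le n/2$, then by (2.4) the number of possibilities, divided by $2^{n^2-n}/n!$, is
$$O\bigl(s_k\,(2n)^k\,2^{-nk/8+k^2/256}\bigr).\tag{2.6}$$

The rest of the paper proves two statements.

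**(I)** $s_n\le2^{n^2+o(n^2)}$.

**(II)** *For every $\kappa>0$ there is an $\epsilon>0$ such that, for large $n$, at most $2^{(1-\epsilon)n^2}$ groups have $k>\kappa n$.*

These imply the Theorem. By (I) there is a constant $C$ with $s_k\le2^{Ck^2}$ for all $k$. If $\kappa$ is small enough, (2.6) is then $O(2^{-nk/9})$ for $1\le k\le\kappa n$, and (II) disposes of the larger $k$.

## 3 Cutting Space into Blocks

Let $\Gamma$ be any space group, with point group $G$ acting on $V=\mathbb Q^n$. The components of $\Gamma$ may be large, so we pass to a normal subgroup whose nontrivial components are small. We use the following facts about a finite group $G$.

**Fact 2.** *A $G$-lattice $L$ of rank $m$ has $|H^1(G,L)|\le2^m$. If $L^G=0$, then $(\mathbb QL/L)^G$ and the group of coinvariants $L_G$ both have order at most $2^m$.*

**Fact 3.** *Up to conjugacy, at most $2^{O(dn\log n)}$ $d$-tuples in $GL_n(\mathbb Q)$ generate finite groups.*

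**Fact 4.** *An $m$-dimensional rational representation of $G$ contains at most $2^{0.97m^2+O(m^{3/2}\log 2m)}$ isomorphism types of full $G$-lattices.*

**Fact 5.** *If $G\le GL_n(\mathbb Q)$ and $L$ has rank at most $n^2$, then for every prime $p$ the $p$-parts of $H^1(G,L)$ and $H^2(G,L)$ have exponent at most $2^{O(\log^2n)}$.*

**Fact 6.** *If $G\le GL_n(\mathbb Q)$ and $L$ has rank at most $n$, the primes greater than $\log n$ contribute a factor $2^{o(n^2)}$ to $|H^2(G,L)|$.*

### 3.1 A Normal Subgroup with Small Components

Put $M_0=\lceil\log^7n\rceil$, $M=M_0^2$ and $d=\lceil n/\log^4n\rceil$.

**(3.1)** *There is a subgroup $B\trianglelefteq G$ such that $G/B$ is generated by $d$ elements and every nontrivial isotypic component of $B$ has dimension at most $M$.*

We maintain a decomposition of $V$ that $G$ permutes, with each summand irreducible under its stabilizer, and a normal subgroup $B$ that preserves every summand. We start with a decomposition into irreducibles and $B=G$.

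Take an orbit of $l$ summands of dimension greater than $M_0$ on which $B$ acts nontrivially. If their stabilizers are primitive on them, replace $B$ by its kernel on the orbit. If not, split one summand into parts that its stabilizer permutes primitively, transport this splitting around the orbit, and replace $B$ by the subgroup preserving all the parts.

In either case the old $B$ modulo the new has a series with $l$ factors, each subnormal in a primitive group of degree at most $n$. By (Q6) it needs $O(l\log n)$ generators. There are at most $\log n$ generations of summands, each with at most $n/M_0$ large members. So the process uses $O(n\log^2n/M_0)$ generators, and it leaves all irreducible constituents of $B$ with dimension at most $M_0$.

If $B$ still has a nontrivial isotypic component of dimension greater than $M$, replace $B$ by its kernel on the $l$ images of that component under $G$. This uses $O(lM_0\log M_0)$ generators, by (Q1), and raises $\dim V^B$ by more than $lM$. Repeating it uses $O(n\log M_0/M_0)$ generators in all, which proves (3.1).

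### 3.2 The Frame

Write $V=V_0\oplus V_1\oplus\dots\oplus V_t$, where $V_0=V^B$ and the *blocks* $V_1,\dots,V_t$ are the other isotypic components of $B$. Put $m_j=\dim V_j$. We list the blocks of dimension greater than 1 first.

Let $\Gamma_B$ be the preimage of $B$ in $\Gamma$. It induces a space group $\Lambda$ on the sum of the blocks, and an isotypic space group $\Delta_j$, with lattice $L_j$, on $V_j$. The stabilizer of $V_j$ in $G$ induces a finite group $G_j\le GL(L_j)$.

We call the list of pairs $(\Delta_j,G_j)$ the *frame*. We take each pair from a fixed set of representatives of the affine classes of such pairs. The bases in a $G$-orbit of blocks are chosen to correspond under elements of $G$, so every element of $G$ acts on the blocks as a permutation followed by an element of $\prod G_j$.

By Facts 3 and 4 there are $2^{M^{O(1)}}$ possibilities for $G_j$. The same is true of the point group of $\Delta_j$ and of its extension class. So there are $2^{o(n^2)}$ frames.

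**(3.2)** *There is an integer $q$, depending only on $n$, such that $\log q=(\log n)^{O(1)}$ and $\Lambda'\ge\prod qL_j$.*

Let $\mu$ be Minkowski's number (Q1) for dimension $M$, and let $L_\Lambda$ be the lattice of $\Lambda$. The $\mu$th power of any element of $\Lambda$ is a translation, so $\mu L_j$ lies in the projection of $L_\Lambda$ to $V_j$.

Only primes up to $M+1$ divide $|B|$. By Fact 5, some integer $e$ depending only on $n$, with $\log e=(\log n)^{O(1)}$, kills the extension class of the sublattice $L_\Lambda\cap V_j$ in $L_\Lambda$. So there is a $B$-map $L_\Lambda\to L_\Lambda\cap V_j$ that is multiplication by $e$ on this sublattice. Since $V_j$ is an isotypic component, the map is $e$ times the projection.

Finally, if $v\in L_\Lambda\cap V_j$, summing the commutators $v-gv$ over the point group of $\Delta_j$ shows that $\mu v\in\Lambda'$. We may therefore take $q=\mu^2e$.

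Fix an integer $w=(\log n)^{O(1)}$ such that $2^w$ exceeds both $q\mu$ and the orders of all the groups $\Delta_j/qL_j$.

### 3.3 Recovering the Group

**(3.3)** *Given the frame and $\Lambda$, there are at most $2^{0.97m_0^2+o(n^2)}\,|\Lambda^{ab}|^{m_0}$ possibilities for $\Gamma$.*

Let $L_0$ be the group of translations of $\Gamma$ in $V_0$. The quotient $\Pi=\Gamma/L_0$ is a subgroup of $GL(V_0)\times\operatorname{Aff}(V_1\oplus\dots\oplus V_t)$. It contains $\Lambda$ as a normal subgroup with quotient $G/B$, so it is generated by $\Lambda$ and $d$ further elements.

By Fact 3, their linear parts on $V_0$ can be chosen in $2^{O(dn\log n)}$ ways, up to change of basis. Their linear parts on the blocks can be chosen in $(t!\prod|G_j|)^d=2^{O(dn\log n)}$ ways. Two affine maps that normalize $\Lambda$ and have the same linear part differ by a translation that is $B$-fixed modulo $L_\Lambda$. So by Fact 2 each translation part has at most $2^n$ values modulo $L_\Lambda$. There are thus $2^{o(n^2)}$ possibilities for $\Pi$.

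Fact 4 counts the choices for $L_0$. With $\mathbb T=V_0/L_0$, the group $\Gamma$ is then determined by a class in $H^1(\Pi,\mathbb T)$. Inflation and restriction give
$$|H^1(\Pi,\mathbb T)|\le|H^1(G/B,\mathbb T)|\cdot|\Lambda^{ab}|^{m_0}.$$
The group $H^1(G/B,\mathbb T)$ has rank at most $dn$ and embeds in $H^1(G,\mathbb T)=H^2(G,L_0)$. By Fact 5 the primes up to $\log n$ contribute $2^{O(dn\log^3n)}=2^{o(n^2)}$ to its order, and Fact 6 covers the other primes. This proves (3.3).

## 4 Enumerating the Couplings

It remains to count the groups $\Lambda$ in a given frame. Let $\Lambda_j$ be the projection of $\Lambda$ to the first $j$ blocks, and let $K_j=\Lambda_j\cap\Delta_j$. Then $\Lambda_j$ fibers over $\Lambda_{j-1}$ with kernel $K_j$, and is determined by the *coupling*, an epimorphism
$$\phi_j:\Lambda_{j-1}\to\Delta_j/K_j .$$
For a one-dimensional block this is the coupling of [CDHT]. The fibration is circular when $K_j$ consists of translations, and is an interval fibration otherwise.

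By (3.2) we may work modulo the lattices $qL_j$, and we do so without changing notation. Thus $|\Delta_j|\le2^w$ and $|\Lambda|\le2^{nw}$. When we call a subgroup of $\Delta_j$ a lattice, or apply one of the Facts to it, we mean its preimage in the space group.

### 4.1 Epimorphisms Vary Mainly in Abelian Subgroups

**(4.1)** *Let $F$ and $Q$ be groups of orders at most $2^N$ and $2^w$, where $N,w\ge1$ are integers. The epimorphisms $F\to Q$ fall into at most $2^{6w^2\sqrt N}$ classes, such that the members of each class agree modulo some abelian normal subgroup of $Q$.*

Call a normal subgroup *small* if its order is at most $2^{\sqrt N}$. Let $S$ be the product of the small normal subgroups of $F$.

If $[F:S]>|Q|$, fix $|Q|+1$ elements in different cosets of $S$. Every epimorphism identifies two of them, and so kills one of at most $|Q|^2$ specified elements outside $S$. The normal closure of that element is not small. We record the element, factor out its normal closure, and begin again, keeping the same meaning of "small". This can happen at most $\sqrt N$ times.

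We may now suppose that $[F:S]\le|Q|$. Write $S$ as a product of at most $N$ small normal subgroups. For each epimorphism $\phi$, some product $C$ of at most $w$ of them has $\phi(C)=\phi(S)$. We record $C$, the restriction $\phi|_C$, and the values of $\phi$ on $w$ fixed elements that generate $F$ modulo $S$. The logarithm of the number of records is at most
$$2w\sqrt N+w\log(N+1)+w^2\sqrt N+w^2\le6w^2\sqrt N.$$

Suppose $\phi$ and $\psi$ have the same record. Then they agree modulo $\phi(C)$. Also $\phi(g)$ and $\psi(g)$ induce the same automorphism of $\phi(C)$, for every $g$. So they agree modulo the center of $\phi(C)$, which is abelian and normal in $Q$.

### 4.2 Describing a Coupling

For $F\le\Lambda$, let $K_j(F)\le K_j$ be the intersection of $\Delta_j$ with the projection of $F$ to the first $j$ blocks. Put $r=\lceil n^{2/3}\rceil$.

**(4.2)** *There are normal subgroups $R_j\le K_j\le A_j$ of $\Delta_j$, with $A_j/R_j$ abelian, having the following properties.*

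- *Some subgroup $F\le\Lambda$, generated by $O(r\log n)$ elements, has $|K_j(F)|\ge|R_j|$ for all $j$.*
- *The reduction of $\phi_j$ modulo $A_j$ belongs to a list of $2^{o(n)}$ homomorphisms that depends only on $\Lambda_{j-1}$, $\Delta_j$, $R_j$ and $A_j$.*

Fix $j$, and drop it from the notation for $\Delta$ and $K$. Put $E=2^{6w^2\sqrt{nw}}$ and $\beta=2^{-2w^2-2}$.

For each tuple $\mathbf h\in\Lambda_{j-1}^r$ and each $R\trianglelefteq\Delta$, divide the epimorphisms $\langle\mathbf h\rangle\to\Delta/R$ into classes as in (4.1). Consider the classes whose abelian subgroup is $A/R$. Each sends $\mathbf h$ to a single tuple in $(\Delta/A)^r$. Let $\mathcal E(\mathbf h,R,A)$ be the set of these tuples; it has at most $E$ members.

Now choose $r$ independent uniform elements $(h_i,\delta_i)$ of $\Lambda_j\le\Lambda_{j-1}\times\Delta$. Let $F_0$ be the group they generate, and let $\nu_j$ be a median of $|F_0\cap\Delta|$.

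Since $\Delta$ has at most $2^{w^2}$ subgroups, $F_0$ fails to project onto it with probability at most $2^{w^2-r}$. So with probability at least $\frac14$ it does project onto $\Delta$, and $R=F_0\cap\Delta$ has order at most $\nu_j$. In that event $h_i\mapsto\delta_iR$ defines an epimorphism $\langle\mathbf h\rangle\to\Delta/R$. Hence there is a fixed pair $R\le A$ of normal subgroups, with $R\le K$, $|R|\le\nu_j$ and $A/R$ abelian, such that
$$\Pr\bigl[(\delta_iA)_i\in\mathcal E(\mathbf h,R,A)\bigr]\ge\beta .$$
These are our $R_j$ and $A_j$.

Given $\mathbf h$, the tuple $(\delta_iA)_i$ is uniform on a set of size $[KA:A]^r$. Since $E2^{-r}<\beta$, this forces $K\le A$. Therefore $\phi_j$ modulo $A$ belongs to the list of homomorphisms $\Lambda_{j-1}\to\Delta/A$ that send a random $\mathbf h$ into $\mathcal E(\mathbf h,R,A)$ with probability at least $\beta$.

Suppose this list had $l=\lceil2E/\beta\rceil$ distinct members. The expected number of them sending $\mathbf h$ into $\mathcal E(\mathbf h,R,A)$ would be at least $2E$. But two distinct homomorphisms agree on $\mathbf h$ with probability at most $2^{-r}$, so this expectation is at most $E+l^32^{-r}<2E$. The list therefore has fewer than $l=2^{o(n)}$ members.

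Finally, take $\lceil\log2n\rceil$ independent samples of $r$ uniform elements of $\Lambda$. With probability at least $\frac12$, for every $j$ some sample generates a group whose $K_j$ has order at least $\nu_j$. The samples together then generate a suitable $F$, and (4.2) is proved.

The *type* of $\Gamma$ consists of its frame and the groups $R_j,K_j,A_j$, for one fixed way of making all the choices above. There are $2^{o(n^2)}$ types.

### 4.3 Lifting a Coupling

**Fact 7.** *If $\Delta$ is isotypic of dimension $m$, and $A\trianglelefteq\Delta$ has nontrivial point group, then $|A^{ab}|\le4^m$.*

Call the $j$th block *translational* if $A_j$ is a lattice. In that case put $x_j=y_j=m_j$. Otherwise $|A_j/R_j|\le4^{m_j}$ by Fact 7, and we put
$$x_j=\log[K_j:R_j],\qquad y_j=2m_j-x_j\ \ge\ \log[A_j:K_j].$$
In both cases $x_j,y_j\ge0$ and $x_j+y_j=2m_j$. Write $X=\sum x_j$ and $Y=\sum y_j$.

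For $i<j$, let $c_{ij}$ be the least of those of the following numbers that apply:

- **(a)** $x_iy_j$, always;
- **(b)** $\frac{15}4m_im_j$, if $m_i\ge2$;
- **(c)** $3$, if $m_i=m_j=1$, except when both $K_i=\Delta_i$ and $K_j=\Delta_j'$.

**(4.3)** *Given the type and $\Lambda_{j-1}$, there are at most $2^{\sum_{i<j}c_{ij}+o(n)}$ possibilities for $\phi_j$. Moreover $\log|\Lambda^{ab}|\le X+o(n)$.*

By (4.2) we may fix $\phi_j$ modulo $A_j$. Its lifts are no more numerous than the cocycles from $\Lambda_{j-1}$ to the abelian group $Z=A_j/K_j$. Those that vanish on the image of $F$ form a subgroup of index $2^{o(n)}$, and we count only these.

Let $N_i$ be the kernel of $\Lambda_{j-1}\to\Lambda_i$, so that $N_{i-1}/N_i=K_i$. A cocycle $f$ that vanishes on $N_i$ takes its values in $Z^{N_i}$. Its restriction to $N_{i-1}$ is a cocycle on $K_i$ that vanishes on $K_i(F)$. The number of cocycles is at most the product, over $i$, of the numbers of such restrictions.

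For at most $w$ values of $i$, the groups $N_{i-1}$ and $N_i$ have different images in $\Delta_j/A_j$. For these we use the trivial bound $2^{w^2}$. For every other $i$, the group $N_{i-1}$ acts trivially on $Z^{N_i}$. The restriction is then a homomorphism, and the cocycle identity gives $f(gkg^{-1})=gf(k)$. So it suffices to show that *at most $2^{c_{ij}}$ equivariant homomorphisms $K_i\to Z$ vanish on $K_i(F)$.*

(a) If block $i$ is not translational, they factor through a fixed group of order at most $2^{x_i}$. Since $Z$ has either order at most $2^{y_j}$ or rank at most $y_j$, there are at most $2^{x_iy_j}$ of them. If only block $i$ is translational, there are at most $|Z|^{m_i}\le2^{x_iy_j}$. If both are, they are equivariant maps from the lattice $K_i$ to $V_j/K_j$. The representations $V_i$ and $V_j$ have no common constituent, so Fact 2, applied to the lattice $\operatorname{Hom}(K_i,K_j)$, gives the bound $2^{m_im_j}$.

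(b) If block $j$ is translational, this follows from (a). Otherwise $|Z|\le4^{m_j}$, and we use Fact 1.

(c) Again we may suppose that block $j$ is not translational, so $|Z|\le4$. More than 8 maps can occur only if $K_i^{ab}$ and $Z$ are both $\mathbb F_2^2$ and all 16 maps between them are equivariant. Both actions are then trivial. But $D$ interchanges the two classes of reflections in each of its dihedral subgroups of index 2. Hence $K_i=\Delta_i$, $A_j=\Delta_j$ and $K_j=\Delta_j'$.

As for $\Lambda^{ab}$, its exponent is at most $2^w$, so the image of $F$ in it has order $2^{o(n)}$. The quotient is filtered by quotients of the groups $K_i/K_i(F)[K_i,\Delta_i]$. These have order at most $2^{x_i}$, by Fact 2 in the translational case. This proves (4.3).

### 4.4 The Total

By (3.3) and (4.3), there are at most $2^{\Phi+o(n^2)}$ groups of a given type, where
$$\Phi=\sum_{i<j}c_{ij}+m_0X+0.97m_0^2\ \le\ X(2n-m_0-X)+0.97m_0^2 .$$
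Here we used $\sum c_{ij}\le XY$ and $X+Y=2(n-m_0)$.

We claim that $X(2n-m_0-X)+m_0^2\le n^2$, that is, $m_0(m_0-X)\le(n-X)^2$. This is clear if $X\ge m_0$. Otherwise, since $m_0\le n-X/2$, the left side is at most $(n-X/2)(n-3X/2)\le(n-X)^2$. Hence
$$\Phi\le n^2-0.03\,m_0^2,\tag{4.4}$$
and (I) follows.

## 5 Completing the Enumeration

Let $J$ be the set of one-dimensional blocks, and $b=|J|$. On each of them $\Delta_j=D$, so $\Lambda$ has an image $U\le\mathbb F_2^{2b}$. We call $U$ the *code* of $\Gamma$.

### 5.1 The Code Almost Determines the Group

**(5.1)** *For every $\eta>0$ there is an $\epsilon>0$ such that, for large $n$, every type with $\Phi\ge(1-\epsilon)n^2$ has $b\ge(1-\eta)n$, and has at most $2^{\eta n^2}$ groups with any given code.*

It is enough to consider a sequence of types with $\Phi=n^2-o(n^2)$. We show that $b=n-o(n)$ and that each code allows $2^{o(n^2)}$ groups.

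By (4.4), $m_0=o(n)$, and so $\sum_{i<j}c_{ij}=n^2-o(n^2)$. Since $X+Y\le2n$, both $X$ and $Y$ are $n+o(n)$, and $\sum_{i\ge j}x_iy_j=o(n^2)$.

Divide the list of blocks into an *early* and a *late* part, each of total dimension $n/2+o(n)$. Let $X_{\rm late}$ and $Y_{\rm early}$ be the corresponding partial sums. Their product is $o(n^2)$. Their difference is $o(n)$, because $x_j+y_j=2m_j$. So both are $o(n)$.

Pairs of blocks in the same part therefore contribute only $o(n^2)$, and
$$\sum_{i\text{ early},\ j\text{ late}}(4m_im_j-c_{ij})=o(n^2),$$
where every term is nonnegative.

By (b), the early blocks with $m_i\ge2$ have total dimension $o(n)$. We listed all such blocks first, so $b=n-o(n)$. By (c), with $o(n)$ exceptions the early blocks of $J$ have $K_i=\Delta_i$ and the late ones have $K_j=\Delta_j'$.

Now fix $U$, and project it to longer and longer initial segments of $J$. Each unexceptional early block raises the dimension by 2. As $\dim U\le\log|\Lambda^{ab}|\le n+o(n)$, only $o(n)$ late blocks can raise it at all.

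At any other unexceptional late block, $U$ expresses the two new coordinates as linear functions of the earlier ones, and this determines $\phi_j$. At an unexceptional early block $\phi_j$ is trivial. The remaining blocks have total dimension $o(n)$, and by (4.3) each has at most $2^{4nm_j+o(n)}$ couplings. So there are $2^{o(n^2)}$ choices for $\Lambda$, and by (3.3) the same holds for $\Gamma$.

### 5.2 Exceptional Codes

Fix a positive number $\tau\le10^{-5}$. Call $U\le\mathbb F_2^{2b}$, where $b\le n$, *exceptional* in any of the following cases.

1. It is preserved by an element of $\Omega_b$ that moves at least $\tau n$ basis vectors.
2. Its projection to some set of at most $n/4$ blocks has codimension at least $\tau n$.
3. Some $\omega_T$ with $|T|\ge n/10$ vanishes on a subspace of $U$ of codimension at most $n/200$.

In the first case $\rho\ge\tau n/2$. According as $2b-\rho\ge\tau n/2$ or not, we use the first or second bound of (2.3). This gives at most $2^{n^2-\tau^2n^2/8+o(n^2)}$ codes.

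In the second case we choose the blocks, then $\lceil\tau n\rceil$ independent equations supported on them, and then $U$. This gives at most $2^{\tau n^2/2+(n-\tau n/2)^2+O(n)}$ codes.

In the third we choose $T$, then the subspace by (2.2), and then at most $n/200$ further vectors. This gives at most $2^{n^2-n^2/40+n^2/100+O(n)}$ codes.

So there are at most $2^{(1-\tau^2/9)n^2}$ exceptional codes. Apply (5.1) with $\eta=\tau^2/20$. It follows that, for some $\epsilon>0$, all but $2^{(1-\epsilon)n^2}$ space groups have $b\ge(1-\tau)n$ and an unexceptional code.

### 5.3 An Unexceptional Code Makes Most Lines Clean

Let $\Gamma$ be such a group. It normalizes $\Gamma_B$, so it acts on $\mathbb F_2^{2b}$ through $\Omega_b$ and preserves $U$. Each element moves fewer than $\tau n$ basis vectors. A vector that is moved at all is moved by at least half of this permutation group, so fewer than $2\tau n$ are ever moved.

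Let $J_0$ be the set of blocks in $J$ whose two basis vectors are both fixed by $\Gamma$. Then $|J_0|\ge(1-3\tau)n$. Each member of $J_0$ is a line of $\Gamma$, on which $\Gamma$ and $\Gamma_B$ induce the same group $D$.

Consider the chain of Section 2.3 for $\Gamma$. Its first set has dimension at most $3\tau n$. Let $S$ be its last set of dimension at most $n/4$. Since case 2 fails,
$$\dim\operatorname{Hom}(\Gamma_S,\mathbb F_2)\ge2|S\cap J_0|-\tau n\ge2\dim S-7\tau n .$$
So $\delta(S)\le7\tau n$, and by (2.5), $\dim S\le56\tau n$.

Suppose the chain continues beyond $S$. The next step must adjoin a set $T$ with $|T|\ge n/4-56\tau n$, such that $\omega_T$ vanishes on the image of $\Gamma^S$.

Let $\Gamma^*$ be the kernel of $\Gamma_B$ on all the components that are in $S$ or outside $J_0$. Then $\Gamma_B/\Gamma^*$ is a space group of dimension at most $59\tau n$. Deficits are never negative, so the image of $\Gamma^*$ in $U$ has codimension at most $118\tau n\le n/200$. The form $\omega_{T\cap J_0}$ vanishes on this image, and $|T\cap J_0|\ge n/10$. This is case 3, a contradiction.

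So $S$ is the last set in the chain, and $\Gamma$ has at least $(1-56\tau)n$ clean lines. Since $\tau$ can be arbitrarily small, this proves (II), and with it the Theorem.

## Appendix I: Space Groups and the Results Quoted

A *space group* is a discrete cocompact group of isometries of Euclidean $n$-space. By Bieberbach's theorems its translations form a lattice of rank $n$, the quotient (the *point group*) is finite, and isomorphic space groups are affinely conjugate. Every space group can be written in rational coordinates, and we always do this.

We quote the following results, in which all groups are finite.

**(Q1)** (See [Ser].) The orders of subgroups of $GL_m(\mathbb Q)$ all divide Minkowski's number, which is $2^{O(m\log m)}$ and has no prime factor above $m+1$. A $p$-subgroup embeds in $C_p\wr S_k$, where $k=\lfloor m/(p-1)\rfloor$. So it has order at most $p^{2k}$ and embeds in $S_{pk}\le S_{2m}$.

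**(Q2)** [KP] A $p$-subgroup $P$ of $S_N$ has $|P^{ab}|\le p^{N/p}$.

**(Q3)** [AG] If $G\le GL_m(\mathbb F_p)$ and $O_p(G)=1$, then $|G^{ab}|\le p^m$.

**(Q4)** [Col] A subgroup of $GL_f(\mathbb C)$ has an abelian normal subgroup of index $O((f+1)!)$.

**(Q5)** [JP] There is an absolute constant $c$ such that $GL_m(\mathbb F_p)$ has at most $p^{cmd}$ conjugacy classes of irreducible $d$-generator subgroups.

**(Q6)** [HR] A subnormal subgroup of a primitive permutation group of degree $u\ge2$, or of a primitive subgroup of $GL_u(\mathbb Q)$, is generated by $O(\log u)$ elements.

**(Q7)** [Roq] Schur indices of $p$-groups are 1 for odd $p$, and at most 2 for $p=2$. A $p$-group with no normal subgroup $C_p\times C_p$ is cyclic, or is a dihedral, semidihedral or generalized quaternion 2-group.

**(Q8)** [Rei] A maximal order $\mathcal M\supseteq\mathbb ZG$ in $\mathbb QG$ satisfies $|G|\mathcal M\subseteq\mathbb ZG$. Locally at each prime, an $\mathcal M$-lattice is determined up to isomorphism by its span.

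We also use Eichler's class number theorem and mass formula [Rei, Voi].

## Appendix II: On Abelian Quotients

### Fixed Points on a Torus (Fact 2)

The argument is the halving trick of Danzer and Grünbaum [DG], which has been applied to isolated fixed points of crystallographic groups (see [KLP]).

Suppose $L^G=0$. Let $L^+$ be the lattice of vectors $v$ with $v-gv\in L$ for all $g$, so that $L^+/L=(\mathbb QL/L)^G=H^1(G,L)$. Use an invariant inner product. If $x$ lies in the Voronoi cell of $L$ and $v\in L^+$, then
$$2\langle x,v-gv\rangle\le|v-gv|^2 .$$
Averaging over $G$ gives $\langle x,v\rangle\le|v|^2$. So $x/2$ lies in the Voronoi cell of $L^+$, and comparing volumes gives $[L^+:L]\le2^m$.

Applied to the lattice $[L,G]$, this gives $|L_G|\le2^m$. For general $L$, the group $H^1(G,L)$ embeds in $H^1(G,L/L^G)$.

### Nilpotent Groups

Any finite group $N$ has a nilpotent subgroup that maps onto $N^{ab}$. Indeed, a minimal subgroup that does so meets $N'$ inside its own Frattini subgroup.

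Let $a(N)$ be the largest order of an abelian section of $N$. This is submultiplicative on subgroups of direct products. By (Q1) and (Q2), a $p$-subgroup of $GL_m(\mathbb Q)$ has $a\le p^{m/(p-1)}$.

**(A.1)** *A nilpotent group $N\le GL_m(\mathbb Q)$ has $a(N)\le8^{m/2}$. If every prime dividing $|N|$ is at least $p\ge3$, then $a(N)\le p^{m/(p-1)}$.*

We may suppose $N$ irreducible. An absolutely irreducible constituent is a product of characters $\psi_\ell$ of the Sylow subgroups. Put $u_\ell=\psi_\ell(1)[\mathbb Q(\psi_\ell):\mathbb Q]$, and let $u'$ be the product of the $u_\ell$ for odd $\ell$. Then $m\ge u_2u'$.

By (Q7) the Sylow $\ell$-subgroup has a faithful rational representation of degree $u_\ell$, or of degree $2u_2$ if $\ell=2$. For the odd primes dividing $|N|$ we have $u_\ell\ge2$, so the sum of these $u_\ell$ is at most $u'$. This gives the second claim.

For the first claim there are three cases. If $u'=1$, then $a\le2^m$. If $u'\ge2$ and $u_2=1$, then $a\le2\cdot3^{m/2}$ with $m\ge2$. If both are at least 2, then $a\le4^{u_2}3^{u'/2}\le2^m3^{m/4}$. Each of these is at most $8^{m/2}$.

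**(A.2)** *If a 2-group $P$ acts on a lattice $L$ of rank $m$ with no rational constituent of dimension 1, then $|L_P|\le2^{m/2}$.*

Coinvariants are right exact, so we may suppose the action faithful and irreducible. Any $h\in P$ without the eigenvalues $\pm1$ gives $|L_P|\le|\det(1-h)|\le2^{m/2}$.

If $P$ has no normal four-group, then by (Q7) it contains an $h$ with $h^2=-1$. Otherwise it contains an involution $v$ and an element $g$ with $gvg^{-1}=-v$. Then $g^2$ is central in $\langle v,g\rangle$, and $(vg)^2=-g^2$. On each constituent of this subgroup, either $g$ or $vg$ will serve as $h$.

### The Order of an Abelianization (Fact 7)

Let $A$ have lattice $L$ and point group $N$. Since $\Delta$ is isotypic, no nontrivial normal subgroup of its point group fixes a nonzero vector. In particular $L$ has rank $m$. Also $|A^{ab}|\le|N^{ab}|\,|L_N|$.

If $O_2(N)=1$, then $N$ acts faithfully on $L/2L$, and the claim follows from (Q3) and Fact 2.

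Otherwise take a nilpotent subgroup $N_0=C\times O$ that maps onto $N^{ab}$, where $C$ is a 2-group and $O$ has odd order. Put $P=O_2(N)C$. This is a normal 2-subgroup of $N_1=PO$, and it fixes no nonzero vector.

We have $|N^{ab}|\le a(N_0)$ and $|L_N|\le|L_{N_1}|$. Filtering by irreducible constituents of $N_1$, it suffices to prove that
$$a(N_0)\,|L_{N_1}|\le4^u$$
when $N_1$ acts faithfully and irreducibly in dimension $u$.

The constituents of $P$ all have the same dimension. If this is at least 2, we use (A.1) and (A.2). If it is 1, then $O$ permutes the eigenspaces of $P$ transitively. Since $C$ commutes with $O$, it acts by scalars, and so $a(N_0)\le2a(O)\le2\cdot3^{u/2}$.

For $u\ge5$ this is at most $2^u$. The bound $a(N_0)\le2^u$ also holds for $u=1$, and for $u=3$, where $|O|\le3$. In these cases Fact 2 finishes the proof.

For $u=2$ or $4$, the number of eigenspaces is odd and divides $u$, so it is 1. Then $-1\in P$ and $O$ is irreducible. So $L_{N_1}$ is killed by both $2$ and $|O|$, and is trivial. Since $2\cdot3^{u/2}\le4^u$, we are done.

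### Generators of an Abelianization (Fact 1)

Let $K$ have lattice $L$ and point group $N$. If $N=1$, then $m$ generators suffice. Otherwise $K^{ab}$ is an extension of $N^{ab}$ by a quotient of $L_N$. The group $N^{ab}$ has rank at most $m$, by (Q1) and (Q2) applied to Sylow subgroups. The constituents of $N$ all have the same dimension.

Suppose this dimension is at least 2, and let $\chi$ be the character. Every complex constituent $\psi$ has Frobenius–Schur indicator at most $\psi(1)/2$, because a real linear character is rational. So some $g\in N$ has $\chi(g^2)\le m/2$, and then $g^2$ fixes a subspace of dimension at most $3m/4$.

The characteristic polynomial of $g$ therefore has at most $7m/8$ irreducible factors. Filtering $L$ by fractional ideals of cyclotomic fields, we see that $L/(g-1)L$ needs at most one generator for each factor. So $m+7m/8$ generators suffice.

Suppose instead that $N$ is diagonal, with $e$ eigenspaces, so that $N\le\mathbb F_2^e$. If $e=1$, then $1+m\le3m/2$ generators suffice. If $e\ge2$, then $\Delta$ permutes the eigenspaces transitively, so some element $g$ fixes none of them. Every $\mathbb F_2[g]$-submodule of $\mathbb F_2^e$ is then generated by $e/2$ elements, and again $3m/2$ generators suffice.

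## Appendix III: Details on Lattices and Cohomology

### Tuples (Fact 3)

Take a prime $p$ with $n+1<p\le2n+2$. Reduce the tuple modulo $p$, using an invariant lattice. Reduction is injective on the group it generates, whose order is prime to $p$. So the reduced tuple determines both the group and its character, and hence the original tuple up to conjugacy.

The reduction is completely reducible. On a constituent of dimension $m$, the image is one of $p^{cmd}$ groups, by (Q5). This image lifts to $GL_m(\mathbb C)$, and its abelian subgroups have order less than $p^m$. By (Q4) it has order $p^{O(m)}$, and so contains $p^{O(md)}$ tuples. Multiplying over the constituents, and allowing $2^n$ choices for their dimensions, proves Fact 3.

### Exponents (Fact 5)

We may restrict to a Sylow $p$-subgroup $P$. By (Q1) it has exponent at most $2n$, and its Frattini series $P=P_0>P_1>\cdots$ has length at most $\log2n$. Filter $L$ by the sublattices $L^{P_i}$. It suffices to bound the exponent by $n^{O(1)}$ for each layer.

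For the layer on which $P$ acts trivially, $H^1=0$ and $H^2$ is killed by the exponent of $P$.

On any other layer, some $P_{i+1}$ acts trivially, while the elementary abelian group $P_i/P_{i+1}$ fixes no nonzero vector. An average element of this group fixes a proportion $1/p$ of the dimension. Choosing elements successively, we find a group $Q$ between $P_{i+1}$ and $P_i$ that fixes no nonzero vector and has $l=[Q:P_{i+1}]\le pn^2$.

Let $\mathbb T$ be the rational span of the layer modulo the layer. Then $l$ kills $\mathbb T^Q$, and hence kills $H^1=\mathbb T^P$. By inflation and restriction, $H^2=H^1(P,\mathbb T)$ is filtered by subgroups of
$$H^1(P/P_i,\mathbb T^{P_i}),\quad H^1(P_i/Q,\mathbb T^Q),\quad H^1(Q/P_{i+1},\mathbb T),\quad\operatorname{Hom}(P_{i+1},\mathbb T).$$
So its exponent is at most $2nl^3$.

### Lattices for a $p$-Group

Let $P$ be a $p$-group. In this subsection a *lattice* in a rational representation $W$ means a full $\mathbb Z_pP$-lattice in $W\otimes\mathbb Q_p$. We write $s(W)=\dim(W/W^P)/(p-1)$.

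On a nontrivial irreducible, a central element $z$ of order $p$ in the image acts as a primitive $p$th root of unity $\zeta$, and $|\det(1-z)|=p^{s(W)}$. By filtration, any $\mathbb Z_pP$-lattice $Y$ has $|H^1(P,Y)|\le p^{\operatorname{rank}(Y/Y^P)/(p-1)}$. If $Y^P=0$, the same bound holds for $|Y_P|$.

**(A.3)** *For lattices $Y_1,Y_2$ in nontrivial irreducibles $W_1,W_2$, with $s_i=s(W_i)$, we have $|\operatorname{Ext}(Y_1,Y_2)|\le p^{s_1s_2}$.*

Take $z$ central of order $p$ in the image of $P$ on $W_1\oplus W_2$. If $z$ is nontrivial on both, every extension is a module over the discrete valuation ring $\mathbb Z_p[\zeta]$. So $\operatorname{Ext}$ is $H^1$ of the lattice $\operatorname{Hom}_{\mathbb Z_p[\zeta]}(Y_1,Y_2)$, which has rank $(p-1)s_1s_2$.

If $z$ is trivial on $W_1$, then $\operatorname{Ext}=\operatorname{Hom}_P(Y_1,(\mathbb Q_pY_2/Y_2)^z)$. The target has $s_2$ composition factors, all trivial, and each receives at most $p^{s_1}$ maps. The remaining case is dual.

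**(A.4)** *If $W^P=0$ and $\dim W=u$, then $W$ has at most $p^{s(W)^2/2+O(u\log2u)}$ isomorphism types of lattices. The error term can be omitted if $p(p-1)>u$.*

We use induction on $u$. By (A.3) we may suppose $W$ faithful and irreducible. If $P$ is cyclic there is just one type. This is always the case when $p(p-1)>u$.

If $P$ is dihedral, semidihedral or generalized quaternion, then $|P|\le4u$, and each lattice is generated by two elements over a cyclic subgroup of index 2. By (Q8) we may suppose that it lies between $|P|Y^+$ and $Y^+$, for a fixed lattice $Y^+$. This leaves at most $(4u)^{2u}$ choices.

Otherwise $P$ has a normal subgroup $C_p\times C_p$, whose centralizer $N$ has index $p$. The fixed spaces of its $p$ noncentral subgroups of order $p$ give a decomposition $W=W_1\oplus\dots\oplus W_p$ into distinct $N$-irreducibles, which $P$ permutes transitively. Every lattice $Y$ satisfies $pY\subseteq\bigoplus(Y\cap W_i)$.

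Fix the $N$-isomorphism type of $Y$. Since $\operatorname{End}_P(W)=\operatorname{End}_N(W_1)$, we may fix $Y\cap W_1$ itself, and with it every $Y\cap W_i$. Then $Y$ is determined up to $\prod\operatorname{Aut}_N(Y\cap W_i)$. Elements congruent to 1 modulo $p$ preserve $Y$, so there are at most $p^u$ possibilities.

If $\nu$ denotes the logarithm to base $p$ of the number of types, we obtain
$$\nu(W)\le u+\binom p2\Bigl(\frac{s(W)}p\Bigr)^2+p\,\nu(W_1),$$
which completes the induction.

Now let $W$ be arbitrary, of dimension $m$, and put $s=s(W)$. A lattice in $W$ is an extension of a trivial lattice by a lattice $Y$ without fixed vectors. Its type is determined by $Y$ and by the subgroup of $H^1(P,Y)$ that the components of the extension class generate. If this subgroup needs exactly $t$ generators, then $(p-1)s+t\le m$, and the lattice is the direct sum of a trivial lattice and one with only $t\le s$ trivial constituents.

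Such a subgroup has at least $p^{t^2}/4$ generating $t$-tuples, so there are at most $4p^{t(s-t)}$ of them. Completing the square gives
$$\frac{s^2}2+t(s-t)\le\frac{3\,((p-1)s+t)^2}{4p^2-4p-2}.$$

Summary: apart from the error term in (A.4), the number of types is at most $4(s+1)\,p^{3m^2/(4p^2-4p-2)}$.

### Lattices for Any Finite Group (Fact 4)

By Fact 2, $|\operatorname{Ext}(L_1,L_2)|\le2^{m_1m_2}$ for $G$-lattices of ranks $m_1$ and $m_2$. So we may suppose that $G\ne1$ acts faithfully and irreducibly on $W$, of dimension $m$.

*The local types.* Let $P$ be a Sylow $p$-subgroup, and fix the type $Y$ of the restriction of $L\otimes\mathbb Z_p$ to $P$. At most $s\le m/(p-1)$ indecomposable summands of $L\otimes\mathbb Z_p$ are acted on nontrivially by $P$.

Each of these is a summand of $\operatorname{Ind}_P^GY$ whose span embeds in $W\otimes\mathbb Q_p$. By Krull–Schmidt and Frobenius reciprocity there are at most $m^2$ types of such summands. The remaining summands form a lattice for a $p'$-group, and this is determined by its character. So $Y$ allows at most $(m^2+1)^s$ types of $L\otimes\mathbb Z_p$.

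Multiplying over the primes $p\le m+1$, we find at most $2^{\lambda m^2+O(m^{3/2}\log2m)}$ genera of lattices, where
$$\lambda=\sum_p\frac{3\log p}{4p^2-4p-2}<0.97 .$$
[The primes up to 13 contribute less than $0.898$. The others contribute less than $0.069$, since their terms are at most $\frac34\log p/(p-1)^2$ and $\sum_p\log p/(p-1)^2=1.770\ldots$.]

*The size of a genus.* Let $\mathcal D=\operatorname{End}_G(W)$ have index $\iota$ and center of degree $z$. Let $f$ be the degree of an absolutely irreducible constituent of $W$. Then $m=z\iota f$ and $\dim\mathcal D=z\iota^2\le m$.

An abelian normal subgroup of $G$ has rank at most $f$. By Clifford's theorem its characters on $W$ all have the same order $e$, where $\varphi(e)\le m$. So (Q4) gives $\log|G|=O(f\log2m)$, and therefore
$$\dim\mathcal D\cdot\log|G|=O(\iota m\log2m)=O(m^{3/2}\log2m).\tag{A.5}$$

By (Q8), $\operatorname{End}_G(L)$ contains $|G|\mathcal O$, where $\mathcal O=\operatorname{End}_G(\mathcal ML)$ is a maximal order of $\mathcal D$. Comparing adelic double cosets, the genus of $L$ has at most $h(\mathcal O)\,|G|^{\dim\mathcal D}$ members, where $h(\mathcal O)$ is the class number.

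The center of $\mathcal D$ lies in the $|G|$th cyclotomic field, so its discriminant is at most $|G|^z$. Also $\mathcal D$ ramifies at no finite prime that is prime to $|G|$. Minkowski's bound and Eichler's theorem now give $h(\mathcal O)\le|G|^{O(z)}$; for a totally definite quaternion algebra the mass formula replaces Eichler's theorem. With (A.5), this proves Fact 4.

### Large Primes (Fact 6)

Filter $L$ by irreducible layers. Suppose $G$ acts on a layer of rank $m$ with kernel $N$. Inflation and restriction give
$$|H^2(G,L)|\le|H^2(G/N,L)|\cdot|N^{ab}|^m .$$
Applying (A.1) to a nilpotent subgroup that maps onto $N^{ab}$, we see that the primes above $\log n$ contribute $2^{o(n)}$ to $|N^{ab}|$. So it remains to treat a faithful irreducible $L$, and we keep the notation above.

For a Sylow subgroup $P$ we have $|P|\le p^{2s}$. As a $P$-lattice, $L\otimes\mathbb Z_p=Y\oplus\mathbb Z_p^l$, where $Y$ has at most $s$ trivial constituents. Each trivial constituent contributes at most $|P|$ to $|H^2(P,Y)|$.

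A nontrivial irreducible constituent $Y_1$, with kernel $N_1$ and invariant $s_1$, contributes at most $|P|^{s_1}$. To see this, put $\mathbb T=\mathbb Q_pY_1/Y_1$ and take $z$ central of order $p$ in $P/N_1$. Then $H^1(\langle z\rangle,\mathbb T)=0$, so $H^1(P,\mathbb T)$ is filtered by subgroups of $H^1((P/N_1)/\langle z\rangle,\mathbb T^z)$ and $\operatorname{Hom}_P(N_1,\mathbb T)$. Since $|\mathbb T^z|=p^{s_1}$, each composition factor of $P$ contributes at most $p^{s_1}$. Altogether $|H^2(P,Y)|\le p^{4s^2}$.

Now consider the classes $c\in H^2(G,L\otimes\mathbb Z_p)$ whose restriction to $P$ has zero component in $H^2(P,Y)$. The other component is a homomorphism $P\to(\mathbb Q_p/\mathbb Z_p)^l$, which has one of at most $p^{4s^2}$ kernels.

If $c$ and $c'$ give the same kernel, then $\operatorname{res}c'=\alpha\operatorname{res}c$ for some $P$-endomorphism $\alpha$ of $L\otimes\mathbb Z_p$. Corestriction gives
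$$[G:P]\,c'=(\operatorname{Tr}_P^G\alpha)\,c .$$
So $c'$ lies in the cyclic $\operatorname{End}_G(L\otimes\mathbb Z_p)$-module generated by $c$, which has order at most $|P|^{\dim\mathcal D}$.

The $p$-part of $|H^2(G,L)|$ is therefore at most $p^{8s^2}|P|^{\dim\mathcal D}$. By (A.5), the logarithm of the product over $p>\log n$ is at most
$$8m^2\sum_{p>\log n}\frac{\log p}{(p-1)^2}+O(m^{3/2}\log2m).$$
The sum of this over the layers is $o(n^2)$, as required.
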